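\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\OO}{{\rm O}}
\newcommand{\pp}{\mathsf p}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title[Corrections to scaling for the Ising susceptibility]{Functional form for the corrections to scaling of the susceptibility in the square lattice Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The zero field susceptibility of the square lattice Ising model diverges like $|\tau|^{-7/4}$, where $\tau$ measures the distance from the critical temperature. In 2001 Orrick, Nickel, Guttmann and Perk conjectured the form of its complete asymptotic expansion. There should be a scaling part, equal to $|\tau|^{-7/4}$ times an elementary factor and a series in $\tau^2$, and a background made of terms $\tau^q\log^p|\tau|$ with $p^2\le q$, the same on both sides of the transition. We prove this conjecture, together with the rational values they found for the first five corrections in the scaling part. The method is that used for finite size corrections at the soft edge of random matrix ensembles. The Fredholm series for the spin correlation is expanded about its scaling limit in a variable for which the odd corrections vanish, and the leading correction is given as a differential operator acting on the scaling function. This expansion is then matched with a second one, valid at short distances. In the final section we also obtain the expansion at non-zero wave vector, which covers the antiferromagnet.
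\end{abstract}

\maketitle

\section{Introduction}

A scaling limit is always tested against data taken some way from the limit, and so the form of the corrections matters. The best studied example in statistical mechanics is the susceptibility of the nearest neighbour Ising model on $\mathbb Z^2$. With $K>0$ the coupling divided by the temperature, put
$$
s=\sinh 2K,\qquad \tau=\tfrac12(s^{-1}-s).
$$
The critical point is $\tau=0$, and $\tau>0$ is the high temperature phase. Let $C(x)=\langle\sigma_0\sigma_x\rangle$ be the infinite volume correlation in zero field. The square of the spontaneous magnetisation is $\mathcal M^2=(1-s^{-4})^{1/4}$ for $\tau<0$, and $\mathcal M^2=0$ for $\tau>0$. Up to a factor of the temperature, the susceptibility is
\begin{equation}\label{1.1}
\chi=\sum_{x\in\mathbb Z^2}\big(C(x)-\mathcal M^2\big).
\end{equation}
Unlike the free energy and the magnetisation, it has no known closed form.

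Barouch, McCoy, Tracy and Wu \cite{BMW73,WMTB76} expressed the scaling limit of $C(x)$ in terms of a Painlev\'e III transcendent. By splitting (\ref{1.1}) into short and long distances they computed the coefficients of $|\tau|^{-7/4}$ and $|\tau|^{-3/4}$. Aharony and Fisher \cite{AF80} predicted further terms from the renormalisation group, assuming that there are no irrelevant variables. Kong, Au-Yang and Perk \cite{KAP86a,KAP86b} computed the constant term and the term $\tau\log|\tau|$.

The full picture came from Orrick, Nickel, Guttmann and Perk \cite{ONGP01}. They generated several hundred terms of the high and low temperature series, and conjectured that as $\tau\to0^\pm$
\begin{equation}\label{1.2}
\chi\sim A_\pm\,s^{-1/2}|\tau|^{-7/4}\Big(1+\frac{\tau^2}{2}-\frac{\tau^4}{12}+\sum_{k\ge3}\alpha_k^\pm\tau^{2k}\Big)
+\sum_{q\ge0}\ \sum_{p^2\le q}b_{pq}\,\tau^q\log^p|\tau| .
\end{equation}
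Thus the scaling part has no logarithms, and no odd powers apart from those in $s^{-1/2}$, while the background coefficients $b_{pq}$ do not depend on the sign of $\tau$. The value $-1/12$, which was obtained numerically, disagrees with the formula of Aharony and Fisher. The expansion was interpreted through conformal field theory in \cite{CHPV02}, and confirmed to much higher numerical accuracy in \cite{CGNP11}.

The rigorous theory concerns the leading order. Convergence to the scaling limit was proved by Palmer and Tracy \cite{PT81}, and extended to isoradial graphs in \cite{CIM23}. Tracy \cite{Tr91} showed that the short distance behaviour of the scaling function agrees with the critical correlation. As far as we are aware, there has been no proof that $\chi$ has an expansion to all orders, nor that the scaling part is free of logarithms.

A problem of the same kind has been treated in random matrix theory. Forrester and Trinh \cite{FT18} obtained the leading correction to the distribution of the largest eigenvalue in the GUE and LUE. They use scaling variables for which a spurious first correction is absent, expand the kernel with a decaying bound on the remainder, and carry this expansion through the Fredholm determinant. Such corrections were later found to be differential operators acting on the limit law; see \cite{Bo26,FS25}.

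We apply this method to $C(x)$ in \S\ref{s2}. It is not enough by itself, because the corrections are not integrable at the origin. In \S\ref{s3} we therefore expand $C(x)$ about the critical point, with errors that grow only polynomially in $|x|$. The two expansions have a common range of validity. In the final section we use this overlap to prove (\ref{1.2}), as Theorem \ref{t1}, and its analogue at non-zero wave vector. The series are shown to be asymptotic; nothing is claimed about their convergence.

\section{Expansion in the scaling regime}\label{s2}

Throughout, $c$ and $\Lambda$ denote small and large positive constants, which may change from line to line. Implied constants may depend on the order of an expansion and on test functions, but not on the temperature or the position.

\subsection{Expansion of the Fredholm series}

As the temperature variable we use
\begin{equation}\label{2.1}
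\ep=\frac{s^{-1/2}-s^{1/2}}{\sqrt2},\qquad\text{so that}\qquad s+s^{-1}=2+2\ep^2,\quad \tau=\ep\sqrt{2+\ep^2}.
\end{equation}
Then
\begin{equation}\label{2.2}
|1-s^{-4}|^{1/4}=|\ep|^{1/4}\Theta(\ep),\qquad \Theta(\ep)=\sqrt2\,s^{-1/2}(1+\ep^2)^{1/4}(2+\ep^2)^{1/8}.
\end{equation}
Both $K$ and $\Theta$ are analytic at $\ep=0$, and $\Theta(0)\ne0$. A label $\pm$ refers to the sign of $\ep$, and is often omitted. We put $\iota^+=0$ and $\iota^-=1$, so that $\mathcal M^2=\iota|\ep|^{1/4}\Theta$. The symbol $\sum_n^\pm$ denotes a sum over odd $n\ge1$ for the upper sign, and over even $n\ge0$ for the lower sign.

The starting point is the form factor expansion. For the product form used here see also \cite{Ya84,Ni99,IL11}.

\begin{proposition}[Wu, McCoy, Tracy and Barouch \cite{WMTB76}; Palmer and Tracy \cite{PT81}]\label{p1}
Let $\ep\neq0$ and $x=(M,N)$ with $M\ge1$. Define $\gamma_j>0$ by $\cosh\gamma_j=s+s^{-1}-\cos\theta_j$. Then
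\begin{equation}\label{2.3}
\frac{C(x)}{|\ep|^{1/4}\Theta(\ep)}={\sum_n}^{\pm}\frac1{n!}\int_{(-\pi,\pi)^n}\prod_{j<k}h_{jk}^2\ \prod_{j=1}^n\frac{e^{-M\gamma_j+iN\theta_j}\,d\theta_j}{2\pi\sinh\gamma_j},
\end{equation}
where $h_{jk}=\sin\frac12(\theta_j-\theta_k)/\sinh\frac12(\gamma_j+\gamma_k)$ and the term $n=0$ equals $1$.
\end{proposition}

For $\ep<0$ this is the series of a Fredholm determinant \cite{Pa07}. We work with the series itself, which treats both signs at once. Its terms depend on the temperature only through $\ep^2$. This is the reason for the choices (\ref{2.1}) and (\ref{2.2}), which play the role of the optimal centring in \cite{FT18}.

Introduce the scaling variable
$$
X=2|\ep|x,\qquad z=X_1+iX_2=re^{i\varphi}.
$$
Since $\sinh^2(\gamma_j/2)=\ep^2+\sin^2(\theta_j/2)$, we may change variables by
$$
\sin(\theta_j/2)=|\ep|P_j,\quad \sinh(\gamma_j/2)=|\ep|E_j,\qquad P_j=\sinh\beta_j,\quad E_j=\cosh\beta_j.
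$$
With $w=\ep^2$, $u_j=(1-wP_j^2)^{1/2}$ and $v_j=(1+wE_j^2)^{1/2}$, the $n$-th integral in (\ref{2.3}) becomes $\int I(w)\prod_jd\beta_j/2\pi$ over the region $|\ep P_j|\le1$, where
\begin{multline}\label{2.4}
I(w)=\prod_{j<k}\Big(\frac{P_ju_k-P_ku_j}{E_jv_k+E_kv_j}\Big)^2\\
\times\prod_{j=1}^n\frac1{u_jv_j}\exp\Big(-X_1\frac{\operatorname{arcsinh}(\sqrt wE_j)}{\sqrt w}+iX_2\frac{\arcsin(\sqrt wP_j)}{\sqrt w}\Big).
\end{multline}
In particular $I(0)=\prod_{j<k}\tanh^2\frac12(\beta_j-\beta_k)\prod_je^{-X_1E_j+iX_2P_j}$. For $X_1>0$ write
\begin{equation}\label{2.5}
[O]={\sum_n}^{\pm}\frac1{n!}\int_{\mathbb R^n}O\,I(0)\prod_{j=1}^n\frac{d\beta_j}{2\pi}.
\end{equation}
Thus $[1]$ is the scaling function of \cite{WMTB76}.

\begin{proposition}\label{p2}
There are smooth functions $F_k^\pm$ on $\mathbb R^2\setminus\{0\}$, invariant under the symmetries of the square, with $F_0=[1]$ for $|X_2|<2X_1$, such that for every $\ell\ge1$
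\begin{equation}\label{2.6}
\frac{C(x)}{|\ep|^{1/4}\Theta(\ep)}=\sum_{k<\ell}\ep^{2k}F_k(X)+\OO\big(|x|^{-2\ell}r^{-1/2}e^{-cr}\big),
\end{equation}
uniformly in $x\ne0$ and $0<|\ep|\le\frac12$. With $f_0=F_0-\iota$ and $f_k=F_k$ for $k\ge1$, we have for every multi-index $\alpha$
\begin{equation}\label{2.7}
\partial^\alpha f_k(X)=\OO\big(r^{-2k-|\alpha|-1/2}e^{-cr}\big).
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $|X_2|<2X_1$, so that $r<3X_1$. Let $n\ge1$ and $E=\sum_jE_j$. For complex $w$ with $|w|\le cE^{-2}$ the function $I(w)$ is analytic. In this disc $u_jv_j=1+\OO(wE_j^2)$, the $j$-th exponent in (\ref{2.4}) is $-X_1E_j+iX_2P_j+\OO(rwE_j^3)$, and
$$
\frac{P_ju_k-P_ku_j}{E_jv_k+E_kv_j}=\frac{P_j-P_k}{E_j+E_k}\big(1+\OO(wE_jE_k)\big).
$$
For the numerator in the last estimate, write it as $P_j-P_k+P_jP_k(g(P_j)-g(P_k))$, where $g(P)=(1-\sqrt{1-wP^2})/P$ has derivative $\OO(w)$. Hence, with $c$ small and independent of $n$,
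$$
|I(w)|\le2e^{-X_1E/2}\qquad(|w|\le cE^{-2}).
$$
This remains true if $X$ is moved by a complex vector of length at most $X_1/10$. By Cauchy's inequality the Taylor coefficients of $I(w)=\sum_kI_kw^k$ satisfy $|I_k|\le2(E^2/c)^ke^{-X_1E/2}$. Define $F_k=[I_k/I(0)]$.

Where $\ep^2E^2\le c/2$, the remainder after $\ell$ terms is $\OO((\ep E)^{2\ell}e^{-X_1E/2})$. Elsewhere the Taylor polynomial has this same bound. So does $I(\ep^2)\prod_ju_jv_j$ on its region of integration, because there $|h_{jk}|\le1$, $\gamma_j\ge|\ep|E_j$ and $1=\OO((\ep E)^{2\ell})$. Now use $E^{2\ell}e^{-X_1E/4}=\OO(X_1^{-2\ell})$. What is left factorises over $j$, and the sum over $n\ge1$ of the remainders is
$$
\OO\big((\ep/X_1)^{2\ell}(e^J-1)\big).
$$
Here $J$ is any common bound for the integrals of $e^{-X_1E_1/4}$ against $d\beta_1/2\pi$ and against $d\theta_1/(2\pi\sinh\gamma_1)$. The second measure is at most $\sqrt2\,d\beta_1/2\pi$ for $|\theta_1|\le\pi/2$, and has bounded mass on the rest of the circle. With $K_0$ the modified Bessel function, we can therefore take
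$$
J=\frac{\sqrt2}{\pi}K_0(X_1/4)+\OO(e^{-X_1/4}).
$$
Since $\sqrt2/\pi<1/2$, this gives $e^J-1=\OO(r^{-1/2}e^{-cr})$, and (\ref{2.6}) follows in the sector. The same estimate applied to $I_k$, together with Cauchy's inequality in $X$, gives (\ref{2.7}).

By the symmetry of $C(x)$ we obtain such an expansion in each of four rotated sectors, and these cover $\mathbb R^2\setminus\{0\}$. The coefficients are continuous and the lattices $2|\ep|\mathbb Z^2$ become dense. Induction on $k$ thus shows that the coefficients agree on the overlaps and share the symmetries of $C(x)$.
\end{proof}

\subsection{Characterisation in terms of differential operators}

The first two corrections can be reduced to $F_0$. The tool is integration by parts in the $\beta_j$, as in the usual derivation of the Virasoro constraints of a matrix model. Let $\Delta$ be the Laplacian in $X$, and put
$$
\mathcal N=16\partial_{\bar z}^2-2z\partial_{\bar z},\qquad \bar{\mathcal N}=16\partial_z^2-2\bar z\partial_z .
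$$

\begin{proposition}\label{p3}
The function $F_0$ is radial. With primes denoting $r$ derivatives,
\begin{equation}\label{2.8}
F_1=-\frac12\Big(F_0''+\frac{F_0'}r\Big)-\frac r8F_0'+\frac{\cos4\varphi}{24}\Big(4F_0''-\frac{4F_0'}r-rF_0'\Big).
\end{equation}
For $k=1,2$ the average of $F_k$ over $\varphi$ is $\mathcal D_kF_0$, where
\begin{align*}
\mathcal D_1&=-\tfrac12\Delta-\tfrac18r\partial_r,\\
\mathcal D_2&=\tfrac3{16}\Delta+\tfrac3{64}r\partial_r+\tfrac18\Delta^2+\tfrac1{16}r\partial_r\Delta+\tfrac1{128}r^2\partial_r^2+\tfrac1{2304}\big(\mathcal N\bar{\mathcal N}+12z\partial_z\big).
\end{align*}
\end{proposition}

\begin{proof}
We work in the sector $|\varphi|\le\pi/4$. Put $\pp_k=\sum_je^{k\beta_j}$ and
$$
\mathcal P=\pp_1\pp_{-1},\qquad \mathcal E=\tfrac12(\bar z\pp_1+z\pp_{-1}),\qquad \mathcal S=\tfrac12(z\pp_3+\bar z\pp_{-3}).
$$
The exponential factor in $I(0)$ is $e^{-\mathcal E}$. Inserting $\pp_1$ or $\pp_{-1}$ in (\ref{2.5}) is therefore the same as applying $-2\partial_{\bar z}$ or $-2\partial_z$.

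We expand the factors of (\ref{2.4}), omitting terms $\OO(w^3)$. First,
$$
-\log(u_jv_j)=-\tfrac12\log(1+w-w^2E_j^2P_j^2)=-\tfrac12w+\tfrac1{16}w^2(3+\cosh4\beta_j).
$$
Next,
\begin{align*}
\frac{P_ju_k-P_ku_j}{P_j-P_k}&=1+\tfrac12wP_jP_k+\tfrac18w^2P_jP_k(P_j^2+P_jP_k+P_k^2),\\
\frac{E_jv_k+E_kv_j}{E_j+E_k}&=1+\tfrac12wE_jE_k-\tfrac18w^2E_jE_k(E_j^2-E_jE_k+E_k^2).
\end{align*}
So the pair $j<k$ contributes to $\log(I(w)/I(0))$ the amount
$$
\big(-w+\tfrac38w^2\big)\cosh(\beta_j-\beta_k)+\tfrac1{16}w^2\big(\cosh(3\beta_j+\beta_k)+\cosh(\beta_j+3\beta_k)\big).
$$
The terms from $u_jv_j$ supply exactly the diagonal terms needed to write the sum over pairs in terms of the $\pp_k$. Finally, the $j$-th exponent is
$$
-X_1\big(E_j-\tfrac16wE_j^3+\tfrac3{40}w^2E_j^5\big)+iX_2\big(P_j+\tfrac16wP_j^3+\tfrac3{40}w^2P_j^5\big).
$$
Altogether $\log(I(w)/I(0))=wL_1+w^2L_2+\OO(w^3)$, where
\begin{align*}
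L_1&=-\tfrac12\mathcal P+\tfrac18\mathcal E+\tfrac1{24}\mathcal S,\\
L_2&=\tfrac3{16}\mathcal P-\tfrac3{64}\mathcal E-\tfrac3{128}\mathcal S+\tfrac1{32}(\pp_1\pp_3+\pp_{-1}\pp_{-3})-\tfrac3{1280}(\bar z\pp_5+z\pp_{-5}).
\end{align*}
Hence $F_1=[L_1]$ and $F_2=[L_2+\frac12L_1^2]$.

Assign spin $k$ to $\pp_k$, spin $1$ to $z$ and spin $-1$ to $\bar z$. Integration by parts along $\sum_j\partial_{\beta_j}$ shows that $\partial_\varphi[O]=il[O]$ for a monomial $O$ of spin $l$. In particular $F_0$ is radial. The spins occurring in $F_1$ and $F_2$ are $0,\pm4,\pm8$. By symmetry the average over the circle equals the average over $|\varphi|\le\pi/4$, and this keeps only spin $0$. The averages are therefore
\begin{equation}\label{2.9}
\big[-\tfrac12\mathcal P+\tfrac18\mathcal E\big],\qquad
\big[\tfrac3{16}\mathcal P-\tfrac3{64}\mathcal E+\tfrac12(\tfrac12\mathcal P-\tfrac18\mathcal E)^2+\tfrac1{2304}z\bar z\,\pp_3\pp_{-3}\big].
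\end{equation}
Here $[\mathcal P]$, $[\mathcal E]$, $[\mathcal P^2]$, $[\mathcal P\mathcal E]$, $[\mathcal E^2]$ are obtained from $F_0$ by applying $\Delta$, $-r\partial_r$, $\Delta^2$, $-r\partial_r\Delta$, $r^2\partial_r^2$ respectively.

To eliminate $\pp_{\pm3}$, integrate by parts along $\delta=\sum_je^{2\beta_j}\partial_{\beta_j}$. The divergence of $\delta$ is $2\pp_2$. Also $\delta\pp_k=k\pp_{k+2}$ and
$$
\delta\log\prod_{j<k}\tanh^2\tfrac12(\beta_j-\beta_k)=\sum_{j<k}\frac{2(e^{2\beta_j}-e^{2\beta_k})}{\sinh(\beta_j-\beta_k)}=2\pp_1^2-2\pp_2 .
$$
For $O$ a polynomial in the $\pp_k$ it follows that
$$
\bar z[\pp_3O]=[(z\pp_1+4\pp_1^2)O]+2[\delta O]=\mathcal N[O]+2[\delta O].
$$
Taking $O=1$ gives $\bar z[\pp_3]=\mathcal NF_0$. The reflection $\beta_j\mapsto-\beta_j$ then gives $z[\pp_{-3}]=\bar{\mathcal N}F_0$. As $F_0$ is radial, these say that $[\mathcal S]=\cos4\varphi\,(4F_0''-4F_0'/r-rF_0')$, which proves (\ref{2.8}). Taking $O=\pp_{-3}$ gives
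$$
z\bar z[\pp_3\pp_{-3}]=(\mathcal N\bar{\mathcal N}+12z\partial_z)F_0 .
$$
Substitution in (\ref{2.9}) completes the proof.
\end{proof}

\begin{remark}\label{r1}
(a) The operators $\mathcal D_k$ have polynomial coefficients and annihilate constants. They are sums of parts homogeneous of degree $0$, $-2$ and $-4$. Let $*$ denote the transpose with respect to $dX$. Then $(r\partial_r)^*1=-2$, $(r^2\partial_r^2)^*1=6$ and $(z\partial_z)^*1=-1$, while $\Delta^*1=\mathcal N^*1=0$. Hence
\begin{equation}\label{2.10}
\mathcal D_1^*1=\tfrac14,\qquad \mathcal D_2^*1=-\tfrac6{64}+\tfrac6{128}-\tfrac{12}{2304}=-\tfrac5{96}.
\end{equation}
(b) As a check, substitute the short distance form $r^{-1/4}$ for $F_0$ in (\ref{2.8}), and let $\ep\to0$ at fixed $x$. The relative correction in (\ref{2.6}) becomes $(3\cos4\varphi-1)/(128|x|^2)$. This is $1/(64N^2)$ at $x=(0,N)$ and $-1/(64N^2)$ at $x=(N,N)$, in agreement with the known critical row and diagonal correlations \cite{Wu66}.
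\end{remark}

\section{Expansion at short distances}\label{s3}

For fixed $x$, the correlation is a polynomial in $\log|\ep|$ with analytic coefficients, and the restriction $p^2\le q$ on its terms was found in \cite{ONGP01}. We need to control the dependence on $x$.

\begin{proposition}\label{p4}
There are numbers $C_{pq}(x)$, independent of the sign of $\ep$, with the following property. Put $\kappa=(1+|x|)^5|\ep|\log(1/|\ep|)$. For every $Q\ge1$, uniformly for small $\ep\neq0$ and $\kappa\le c$,
\begin{equation}\label{3.1}
\frac{C(x)}{\Theta(\ep)}=\sum_{p^2\le q<Q}C_{pq}(x)\,\ep^q\log^p|\ep|+\OO(\kappa^Q).
\end{equation}
\end{proposition}

The case $x=0$ is trivial. By symmetry we may take $x=(M,N)$ with $M,N\ge0$ and $n=M+N\ge1$. We write $C(x)$ as a Pfaffian of size $2n$ and perturb it about $\ep=0$. A direct estimate would lose a factor exponential in $n$. This is avoided by using the fact that the transfer matrix is a contraction.

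\subsection{A Pfaffian formula}

We use the fermionic form of the transfer matrix \cite{SML64,Pa07}, for a row of sites $-W\le j\le W$ with free ends. In terms of Pauli matrices, and with $\sinh2K^*=1/s$, put
$$
V_1=\exp\Big(K^*\sum_j\sigma^x_j\Big),\qquad V_2=\exp\Big(K\sum_j\sigma^z_j\sigma^z_{j+1}\Big).
$$
Let $V$ be the multiple of $V_2^{1/2}V_1V_2^{1/2}$ with norm $1$. It is positive definite and has positive entries. Let $\Omega$ be its unit Perron vector, and write $\langle O\rangle_W=(\Omega,O\Omega)$. Then
\begin{equation}\label{3.2}
C(x)=\lim_{W\to\infty}\langle\sigma_0^zV^M\sigma^z_N\rangle_W .
\end{equation}
Indeed, any limit of the strip measures is a Gibbs state. By the Aizenman--Higuchi theorem \cite{Ai80,Hi81} it is a mixture of the plus and minus states, and these have the same two-point function.

The matrices $\Gamma_{2j}=(\prod_{i<j}\sigma_i^x)\sigma^z_j$ and $\Gamma_{2j+1}=(\prod_{i<j}\sigma^x_i)\sigma_j^y$ are unitary and satisfy $\{\Gamma_l,\Gamma_{l'}\}=2\delta_{ll'}$. We have $\sigma_j^x=i\Gamma_{2j}\Gamma_{2j+1}$ and $\sigma_j^z\sigma_{j+1}^z=i\Gamma_{2j+1}\Gamma_{2j+2}$. Thus $V$ is a product of exponentials of quadratic forms in the $\Gamma_l$. Conjugation by $V$ preserves linear forms, and Wick's theorem holds: the expectation $\langle\,\cdot\,\rangle_W$ of an ordered product of an even number of linear forms is the Pfaffian of the expectations of its pairs. For a linear form $\xi$ write $\xi(t)=V^t\xi V^{-t}$.

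Since $e^{-2K^*\sigma_0^x}=\Gamma_0(\Gamma_0\cosh2K^*-i\Gamma_1\sinh2K^*)$, we have
$$
\sigma_0^zV\sigma_0^z=V\zeta\zeta',
$$
where $\zeta,\zeta'$ are the conjugates of these two linear factors by $V_2^{-1/2}$. They are combinations of $\Gamma_{-1},\dots,\Gamma_2$ with coefficients analytic at $\ep=0$. Writing $\sigma_0^zV^M\sigma_N^z=(\sigma_0^zV\sigma_0^z)^M\sigma_0^z\sigma_N^z$, the expectation in (\ref{3.2}) becomes
\begin{equation}\label{3.3}
\Big\langle\prod_{t=1}^M\zeta(t)\zeta'(t)\prod_{j=0}^{N-1}i\Gamma_{2j+1}(M)\Gamma_{2j+2}(M)\Big\rangle_W=:\langle\xi_1\xi_2\cdots\xi_{2n}\rangle_W .
\end{equation}
This is $\Pf T$, where $T$ is antisymmetric with $T_{ij}=\langle\xi_i\xi_j\rangle_W$ for $i<j$.

Let $I\subset\{1,\dots,2n\}$ have even size, and let $T_I$ be the corresponding principal submatrix. Then
\begin{equation}\label{3.4}
|\Pf T_{I^c}|\le\Lambda^{|I|},
\end{equation}
with $\Lambda$ independent of $W$, $x$ and small $\ep$. To see this, use Wick's theorem to write $\Pf T_{I^c}$ as (\ref{3.3}) with the factors $\xi_i$, $i\in I$, deleted. This is the expectation of a product of $M$ matrices, each equal to $V\zeta\zeta'$, $V\zeta$, $V\zeta'$ or $V$, followed by a unitary matrix. The matrix $V\zeta\zeta'=\sigma_0^zV\sigma_0^z$ has norm $1$. The other three have bounded norm, and occur at most $|I|$ times.

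\subsection{The matrix elements}

Let $\mathcal G$ be the lattice Green function
$$
\mathcal G(y)=\frac1{(2\pi)^2}\int_{(-\pi,\pi)^2}\frac{e^{ik\cdot y}\,dk}{4\ep^2+\lambda(k)},\qquad \lambda(k)=4\sin^2\frac{k_1}2+4\sin^2\frac{k_2}2 .
$$

\begin{lemma}\label{l1}
For $\alpha,\alpha'\in\{0,1\}$ there are functions $S_{\alpha\alpha'}(y;\ep)$, analytic at $\ep=0$ and zero for $y$ outside a fixed finite subset of $\mathbb Z^2$, such that for $t\ge0$ and small $\ep\ne0$
\begin{equation}\label{3.5}
\lim_{W\to\infty}\langle\Gamma_{2j+\alpha}\Gamma_{2j'+\alpha'}(t)\rangle_W=\sum_yS_{\alpha\alpha'}(y;\ep)\,\mathcal G\big((t,j'-j)-y\big).
\end{equation}
Furthermore
\begin{equation}\label{3.6}
\mathcal G(y)=g_y(\ep)-2\rho_y(-4\ep^2)\log|\ep| ,
\end{equation}
where $g_y(\ep)$ and $\rho_y(-4\ep^2)$ are analytic and $\OO((1+|y|)^2)$ in the disc $|\ep|\le c/(1+|y|)$. We have $\rho_y(0)=1/4\pi$, and the coefficient of $\lambda^l$ in $\rho_y(\lambda)$ is a polynomial in $y$ of degree at most $2l$.
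\end{lemma}

\begin{proof}
Away from the ends of the row, the maps $\xi\mapsto V_1^{-1}\xi V_1$ and $\xi\mapsto V_2^{-1}\xi V_2$ on linear forms are $\cosh2K^*+J_1\sinh2K^*$ and $\cosh2K+J_2\sinh2K$. Here
$$
J_1:\ \Gamma_{2j}\mapsto i\Gamma_{2j+1},\ \ \Gamma_{2j+1}\mapsto-i\Gamma_{2j},\qquad
J_2:\ \Gamma_{2j+1}\mapsto i\Gamma_{2j+2},\ \ \Gamma_{2j+2}\mapsto-i\Gamma_{2j+1}.
$$
One has $J_1^2=J_2^2=1$ and $(J_1J_2+J_2J_1)\Gamma_l=-\Gamma_{l+2}-\Gamma_{l-2}$, and this last map commutes with $J_1$ and $J_2$. Since $\cosh2K\cosh2K^*=s+s^{-1}$, we obtain Onsager's relation in the form
\begin{equation}\label{3.7}
(4+4\ep^2)\Gamma_l(t)-\Gamma_l(t+1)-\Gamma_l(t-1)-\Gamma_{l+2}(t)-\Gamma_{l-2}(t)=0 .
\end{equation}

Fix $j,\alpha,\alpha'$. Let $U(t,j')$ be the expectation in (\ref{3.5}) for $t\ge0$, and let $U(t,j')=-\langle\Gamma_{2j'+\alpha'}(t)\Gamma_{2j+\alpha}\rangle_W$ for $t<0$. Then $|U|\le1$, because $\|V\|=1$. For $t<0$, $U$ differs from the expectation in (\ref{3.5}) by the anticommutator $\{\Gamma_{2j+\alpha},\Gamma_{2j'+\alpha'}(t)\}$. For each $t$ this is a scalar which is analytic in $\ep$, depends only on $j'-j$ once $W$ is large, and vanishes for all but finitely many $j'$.

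Both the expectation and the anticommutator satisfy (\ref{3.7}) in $(t,j')$. The difference operator in (\ref{3.7}) therefore maps $U$ to a function $S_{\alpha\alpha'}((t,j'-j);\ep)$ supported on $t\in\{-1,0\}$, with the stated properties. For $\ep\ne0$ this equation has only one bounded solution on $\mathbb Z^2$, namely the right hand side of (\ref{3.5}). Every subsequential limit of $U$ is such a solution, and (\ref{3.5}) follows.

The part of $\mathcal G$ coming from $\lambda(k)\ge1$ is analytic and bounded for $|\ep|\le\frac14$. In the rest substitute $2\sin(k_1/2)=\sqrt\lambda\cos\phi$ and $2\sin(k_2/2)=\sqrt\lambda\sin\phi$. This gives
$$
\int_0^1\frac{\rho_y(\lambda)\,d\lambda}{4\ep^2+\lambda},\qquad \rho_y(\lambda)=\frac1{8\pi^2}\int_0^{2\pi}\frac{\cos(k\cdot y)\,d\phi}{\cos(k_1/2)\cos(k_2/2)} .
$$
The function $\rho_y$ is analytic for $|\lambda|<4$, and its Taylor coefficients are as stated. It is bounded uniformly in $y$ for $\lambda\in[0,1]$ and for $|\lambda|\le(1+|y|)^{-2}$. The integral over $\lambda$ equals
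$$
\rho_y(-4\ep^2)\log\frac{1+4\ep^2}{4\ep^2}+\int_0^1\frac{\rho_y(\lambda)-\rho_y(-4\ep^2)}{\lambda+4\ep^2}\,d\lambda .
$$
For $|\ep|\le c/(1+|y|)$ the last integrand is analytic in $\ep$. It is $\OO((1+|y|)^2)$, by Cauchy's inequality when $\lambda\le\frac12(1+|y|)^{-2}$ and directly otherwise. This proves (\ref{3.6}).
\end{proof}

\subsection{Expansion of the Pfaffian}

\begin{proof}[Proof of Proposition \ref{p4}]
Let $W\to\infty$. The times in (\ref{3.3}) are non-decreasing from left to right, so Lemma \ref{l1} gives
$$
C(x)=\Pf T(\ep),\qquad T(\ep)=A(\ep)+B(\ep)\log|\ep| .
$$
The matrices $A$ and $B$ are analytic for $|\ep|\le c/n$, with entries $\OO(n^2)$. The entries of $T(\ep)$ stay bounded as $\ep\to0$, so $B(0)=0$. Hence $T(\ep)\to A(0)$, and (\ref{3.4}) holds for $A(0)$.

Introduce an independent complex variable $\eta$, and put
$$
H=A(\ep)-A(0)+\eta B(\ep)/\ep .
$$
For $|\ep|\le c/2n$ the Schwarz lemma gives $H_{ij}=\OO(n^3(|\ep|+|\eta|))$. The expansion of the Pfaffian of a sum, together with (\ref{3.4}), shows that
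$$
|\Pf(A(0)+H)|\le\sum_I|\Pf H_I|\,\Lambda^{|I|}\le\prod_{i<j}\big(1+\Lambda^2|H_{ij}|\big)\le e^{\OO(n^5(|\ep|+|\eta|))}.
$$
Thus $\Pf(A(0)+H)/\Theta(\ep)$ is analytic and uniformly bounded for $|\ep|,|\eta|\le cn^{-5}$. Take its Taylor polynomial of total degree less than $Q$ and set $\eta=\ep\log|\ep|$. This gives (\ref{3.1}), except that so far the sum is over $p\le q$.

The coefficient of $\log^p|\ep|$ in $\Pf T$ is $\sum_{|I|=2p}\pm\Pf B_I\,\Pf A_{I^c}$. It remains to show that, for fixed $x$,
\begin{equation}\label{3.8}
\Pf B_I=\OO(\ep^{p^2})\qquad(|I|=2p).
\end{equation}
Consider finite combinations $\xi$ of the $\Gamma_l$ with coefficients analytic at $\ep=0$. Each $\xi_i$ is of this kind. Let $\mathcal B(\xi,\xi')$ be the coefficient of $\log|\ep|$ in $\lim_W\langle\xi\xi'\rangle_W$. This form is bilinear. It is antisymmetric because anticommutators are analytic, and $B_{ij}=\mathcal B(\xi_i,\xi_j)$. By Lemma \ref{l1},
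$$
\mathcal B(\Gamma_{2j+\alpha},\Gamma_{2j'+\alpha'})=-2\sum_yS_{\alpha\alpha'}(y;\ep)\,\rho_{(0,j'-j)-y}(-4\ep^2).
$$
This vanishes at $\ep=0$, because the expectation is bounded, and so $\sum_yS_{\alpha\alpha'}(y;0)=0$. Summation against $S_{\alpha\alpha'}(y;0)$ therefore lowers the degree of a polynomial. It follows that the coefficient of $\ep^k$ in the last display is a polynomial in $j'-j$ of degree at most $k-1$.

Let $\Gamma^{(l,\alpha)}$ be the $l$-th forward difference of $j\mapsto\Gamma_{2j+\alpha}$, taken at a site to the left of all those occurring in the $\xi_i$. By what has just been shown,
$$
\mathcal B(\Gamma^{(l,\alpha)},\Gamma^{(l',\alpha')})=\OO(\ep^{l+l'+1}).
$$
Each $\xi_i$ is a finite combination of the $\Gamma^{(l,\alpha)}$ with analytic coefficients. By the minor summation formula, $\Pf B_I$ is then a combination, with analytic coefficients, of Pfaffians of $\mathcal B$ over $2p$ distinct pairs $(l,\alpha)$. Such a Pfaffian is $\OO(\ep^{p+\sum l})$. Each value of $l$ is used at most twice, so $\sum l\ge p(p-1)$. This proves (\ref{3.8}).
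\end{proof}

\section{Consequences for the susceptibility}\label{s4}

We split (\ref{1.1}) into short and long distances, as in \cite{WMTB76}. The principle that two overlapping expansions determine each other's singular behaviour is that of matched asymptotics; compare the singular asymptotics lemma of \cite{BS85}. The version needed here is proved below.

\subsection{Matching the two expansions}

Let $\mathcal L_Q$ be the span of the functions $\ep^q\log^p|\ep|$ with $p^2\le q<Q$, regarded as functions on $\mathbb R\setminus\{0\}$. This space is invariant under $\ep\mapsto a\ep$ for $a>0$. We say that $u$ has a \emph{logarithmic expansion} if for every $m$ it differs by $\OO(|\ep|^m)$ from an element of some $\mathcal L_Q$ as $\ep\to0$. The coefficients with $q<m$ are then unique, and by definition they are the same for both signs of $\ep$.

\begin{lemma}\label{l2}
Let $m>0$ not be an integer. Suppose that for every small $\nu>0$ there is $e_\nu\in\mathcal L_Q$ such that $|u-e_\nu|\le\Lambda\nu^m$ for $\nu/4\le|\ep|\le\nu$. Then $u-e=\OO(|\ep|^m)$ for some $e\in\mathcal L_Q$.
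\end{lemma}

\begin{proof}
For $j\ge j_0$ put $d_j=e_{2^{-j-1}}-e_{2^{-j}}$. This is $\OO(2^{-jm})$ for $\frac14\le2^j|\ep|\le\frac12$. Rescale, and use the equivalence of norms on $\mathcal L_Q$. The part of $d_j$ containing $\ep^q$ is then
$$
\OO\Big(2^{-jm}|2^j\ep|^q\big(1+\big|\log|2^j\ep|\big|\big)^Q\Big)
$$
for all $\ep\ne0$. Let $d_j^<$ and $d_j^>$ be the parts with $q<m$ and $q>m$. The series $e=e_{2^{-j_0}}+\sum_jd_j^<$ converges in $\mathcal L_Q$, and
$$
e-e_{2^{-J}}=\sum_{j\ge J}d_j^<-\sum_{j_0\le j<J}d_j^>.
$$
For $\frac14\le2^J|\ep|\le1$ both sums are $\OO(2^{-Jm})$.
\end{proof}

From now on $R$ is a cutoff such that $R|\ep|^{1/10}$ stays in a fixed compact subset of $(0,\infty)$. Fix $m$. If $\psi$ is bounded with compact support, Proposition \ref{p4} applies on the support of $\psi(x/R)$, with $\kappa=\OO(|\ep|^{1/2}\log(1/|\ep|))$. So for $Q$ large enough
\begin{equation}\label{4.1}
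\frac1\Theta\sum_x\psi(x/R)\,C(x)=e_R(\ep)+\OO(|\ep|^m),\qquad e_R\in\mathcal L_Q .
\end{equation}
If instead $\psi$ is smooth, zero near the origin and constant near infinity, then for $\ell$ large enough
\begin{multline}\label{4.2}
\frac1\Theta\sum_x\psi(x/R)\big(C(x)-\mathcal M^2\big)\\
=\frac14\sum_{k<\ell}|\ep|^{2k-7/4}\int f_k(X)\,\psi\Big(\frac X{2|\ep|R}\Big)dX+\OO(|\ep|^m).
\end{multline}
Indeed, the remainder in (\ref{2.6}) contributes $\OO(|\ep|^{-1/4}R^{2-2\ell})$. By (\ref{2.7}), the $x$ derivatives of order $j$ of $\ep^{2k}f_k(2|\ep|x)\psi(x/R)$ are $\OO(|x|^{-j}|\ep x|^{-1/2})$. Poisson summation thus replaces each sum by an integral, with error $\OO(|\ep|^{-1/4}R^{2-j})$ for every $j\ge3$. In the same way $\sum_x\psi(x/R)=R^2\int\psi+\OO(R^{-j})$ when $\psi$ is smooth with compact support.

For $\psi\in C_c^\infty(\mathbb R^2\setminus\{0\})$ and real $\varrho\ne0$ define
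$$
G_k^\psi(\varrho)=\int F_k^\pm(X)\,\psi\Big(\frac X{2|\varrho|}\Big)dX,
$$
where $\pm$ is the sign of $\varrho$.

\begin{proposition}\label{p5}
For every $k$ and $\psi$, the function $|\varrho|^{2k-7/4}G_k^\psi(\varrho)$ has a logarithmic expansion.
\end{proposition}

\begin{proof}
Restore the term $\mathcal M^2$ in (\ref{4.2}) and compare with (\ref{4.1}). With $\varrho=\ep R$ and $\ell>k$ large, this gives
\begin{equation}\label{4.3}
\sum_{j<\ell}R^{7/4-2j}\,|\varrho|^{2j-7/4}G_j^\psi(\varrho)=4e_R(\varrho/R)+\OO(|\ep|^m).
\end{equation}
Given a small $\nu$, let $\nu/4\le|\varrho|\le\nu$ and take $R=\nu^{-1/9}(1+i/\ell)$ for $i=0,\dots,\ell-1$. Then $|\ep|$ is of order $\nu^{10/9}$, so these values of $R$ are allowed. They turn (\ref{4.3}) into a Vandermonde system for the quantities $\nu^{(2j-7/4)/9}|\varrho|^{2j-7/4}G_j^\psi(\varrho)$, whose matrix does not depend on $\nu$. Each $e_R(\varrho/R)$ belongs to $\mathcal L_Q$ as a function of $\varrho$. Solving the system shows that on this range of $\varrho$ the function $|\varrho|^{2k-7/4}G_k^\psi(\varrho)$ is within $\OO(\nu^{m-2k/9})$ of an element of $\mathcal L_Q$. As $m$ is arbitrary, Lemma \ref{l2} completes the proof.
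\end{proof}

Fix a smooth radial function $\omega$, equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$. Write $\omega_\varrho(X)=\omega(X/2|\varrho|)$ and
$$
G_k(\varrho)=\int\Big(F_k^\pm(X)\big(1-\omega_\varrho(X)\big)-\delta_{k0}\,\iota^\pm\Big)dX .
$$

\begin{corollary}\label{c1}
There are constants $a_k^\pm$ such that $|\varrho|^{2k-7/4}(G_k(\varrho)-a_k^\pm)$ has a logarithmic expansion. Moreover
\begin{equation}\label{4.4}
a_0^\pm=\int f_0^\pm(X)\,dX>0,\qquad a_1^\pm=\tfrac14a_0^\pm,\qquad a_2^\pm=-\tfrac5{96}a_0^\pm .
\end{equation}
\end{corollary}

\begin{proof}
We have $\varrho\,G_k'(\varrho)=G_k^\psi(\varrho)$ with $\psi(y)=y\cdot\nabla\omega(y)$. Integrate the expansion of Proposition \ref{p5} against $d\varrho/\varrho$ on each half line. The exponents $q+7/4-2k$ are never zero. So each term $|\varrho|^{7/4-2k}\varrho^q\log^p|\varrho|$ has a primitive of the same form, in which $\log^p|\varrho|$ is replaced by a polynomial of degree $p$ that is the same for both signs. The constants of integration are the $a_k^\pm$.

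By (\ref{2.7}) the function $f_0$ is integrable, so $G_0(\varrho)\to\int f_0\,dX$ as $\varrho\to0$. It is radial, and positive on the axis $X_2=0$ by (\ref{2.5}). This gives the first statement in (\ref{4.4}).

Let $k=1$ or $2$, and put $d_k=\mathcal D_k^*1$. Since $\omega$ is radial, Proposition \ref{p3} allows us to replace $F_k$ in $G_k$ by $\mathcal D_kF_0=\mathcal D_kf_0$. By Remark \ref{r1}(a),
$$
\mathcal D_k^*(1-\omega_\varrho)=d_k(1-\omega_\varrho)+\sum_{j=0,2,4}|\varrho|^{-j}\psi_j(X/2|\varrho|)
$$
for some $\psi_j\in C_c^\infty(\mathbb R^2\setminus\{0\})$. Also $\int\mathcal D_k^*\omega_\varrho\,dX=0$, because $\mathcal D_k1=0$. Integration by parts therefore gives
$$
G_k(\varrho)=d_kG_0(\varrho)+\sum_{j=0,2,4}|\varrho|^{-j}G_0^{\psi_j}(\varrho).
$$
By Proposition \ref{p5} the expansion of the last sum has all its exponents in $7/4+\mathbb Z$, and so has no constant term. Thus $a_k=d_ka_0$, and (\ref{2.10}) gives the stated values.
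\end{proof}

\subsection{The complete expansion}

\begin{theorem}\label{t1}
The expansion (\ref{1.2}) holds, with $A_\pm=2^{-1/2}\int f_0^\pm(X)\,dX>0$ and with coefficients $b_{pq}$ that do not depend on the sign of $\tau$. That is, for every non-integer $m>0$, the susceptibility differs by $\OO(|\tau|^m)$ from the sum of those terms of (\ref{1.2}) in which the power of $|\tau|$ is less than $m$.
\end{theorem}

\begin{proof}
Insert $1=\omega(x/R)+(1-\omega(x/R))$ in (\ref{1.1}). Apply (\ref{4.1}) to the first part and (\ref{4.2}) to the second. For $\ep<0$, the sum of $-\mathcal M^2\omega(x/R)$ combines with the term $k=0$ of (\ref{4.2}) to give $G_0$. The result is
$$
\frac\chi\Theta=e_R(\ep)+\frac14\sum_{k<\ell}|\ep|^{2k-7/4}G_k(\ep R)+\OO(|\ep|^m).
$$
Now $|\ep R|$ is of order $|\ep|^{9/10}$. By Corollary \ref{c1}, after increasing $Q$, there are $\tilde e_k\in\mathcal L_Q$ such that
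$$
\frac\chi\Theta-\frac14\sum_{k<\ell}a_k^\pm|\ep|^{2k-7/4}=e_R(\ep)+\frac14\sum_{k<\ell}R^{7/4-2k}\tilde e_k(\ep R)+\OO(|\ep|^m).
$$
On the range $\nu/4\le|\ep|\le\nu$ take $R=\nu^{-1/10}$. The right hand side is then an element of $\mathcal L_Q$ plus $\OO(\nu^m)$, so Lemma \ref{l2} applies. Since $m$ is arbitrary,
\begin{equation}\label{4.5}
\chi\sim\frac{\Theta(\ep)}4\,|\ep|^{-7/4}\sum_{k\ge0}a_k^\pm\ep^{2k}+\Theta(\ep)\sum_{p^2\le q}\tilde b_{pq}\,\ep^q\log^p|\ep| ,
\end{equation}
with the $\tilde b_{pq}$ independent of the sign of $\ep$.

It remains to return to the variable $\tau$. The ratio $\ep/\tau$ is an even, analytic and non-vanishing function of $\tau$ near $0$. Substituting it, and multiplying by $\Theta$, can only lower $p$ and raise $q$. So the second series in (\ref{4.5}) takes the form of the background in (\ref{1.2}). By (\ref{2.1}), (\ref{2.2}) and (\ref{4.4}), the first series is $2^{-1/2}a_0^\pm s^{-1/2}|\tau|^{-7/4}$ times the even series
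$$
\Big(1+\frac{\ep^2}2\Big)(1+\ep^2)^{1/4}\Big(1+\frac{\ep^2}4-\frac{5\ep^4}{96}+\cdots\Big)=1+\ep^2+\frac{\ep^4}6+\cdots .
$$
Finally $\ep^2=\sqrt{1+\tau^2}-1=\tau^2/2-\tau^4/8+\cdots$, which turns this into $1+\tau^2/2-\tau^4/12+\cdots$.
\end{proof}

\begin{remark}
(a) Since $s^{-1}=\tau+\sqrt{1+\tau^2}$, the factor multiplying $A_\pm|\tau|^{-7/4}$ in (\ref{1.2}) is
$$
1+\frac\tau2+\frac{5\tau^2}8+\frac{3\tau^3}{16}-\frac{23\tau^4}{384}-\frac{35\tau^5}{768}+\OO(\tau^6),
$$
which is the form given in \cite{ONGP01}. (b) The higher coefficients $\alpha_k^\pm$ are determined by the finite parts $a_k^\pm$ of the integrals of the $f_k^\pm$. We have not evaluated these, nor the $b_{pq}$.
\end{remark}

\subsection{Non-zero wave vector and the antiferromagnet}

For $\mathbf k\in\mathbb R^2$ put $\chi(\mathbf k)=\sum_xe^{i\mathbf k\cdot x}(C(x)-\mathcal M^2)$. Reversing the spins on one sublattice shows that $\chi(\pi,\pi)$ is the susceptibility of the antiferromagnet with coupling $-K$. For this case it was conjectured in \cite{ONGP01} that only the background is present.

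\begin{corollary}
For each fixed $\mathbf k\notin2\pi\mathbb Z^2$ there are coefficients $b_{pq}(\mathbf k)$, independent of the sign of $\tau$, such that as $\tau\to0$
$$
\chi(\mathbf k)\sim\sum_{q\ge0}\ \sum_{p^2\le q}b_{pq}(\mathbf k)\,\tau^q\log^p|\tau| .
$$
\end{corollary}

\begin{proof}
Split the sum using $\omega(x/R)$ as before. With the factor $e^{i\mathbf k\cdot x}$ included, the Poisson summation leading to (\ref{4.2}) has no term of frequency zero. The long distance part is thus $\OO(|\ep|^m)$ for every $m$, and so is the sum of $\mathcal M^2\omega(x/R)e^{i\mathbf k\cdot x}$. By Proposition \ref{p4}, what remains is within $\OO(|\ep|^m)$ of $\Theta e_R(\ep)$ for some $e_R\in\mathcal L_Q$. Lemma \ref{l2} shows that $\chi(\mathbf k)/\Theta$ has a logarithmic expansion. We return to the variable $\tau$ as in the proof of Theorem \ref{t1}.
\end{proof}

\end{document}
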